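\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Gibbs measures for the radial NLS equation]{Gibbs Measures for the Radial NLS Equation in the Full Energy-Subcritical Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the defocusing nonlinear Schr\"odinger equation on $\R^d$, for every $d\geq2$ and every real energy-subcritical power $p$. With a harmonic potential, we prove almost sure global well-posedness and the invariance of the Gibbs measure. Without the potential, the same random data give global solutions, which scatter if and only if $p>1+\frac2d$. We also construct the radial Gibbs measure of the equation without potential, and prove that it is invariant under a unique global flow. The proofs combine a deterministic local theory in $L^{p+1}$ with correlation inequalities.
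\end{abstract}

\maketitle

\section{Introduction}

Deng \cite{De12}, following the one-dimensional work of Burq-Thomann-Tzvetkov \cite{BTT13}, considered the nonlinear Schr\"odinger (NLS) equation with harmonic potential
\begin{equation}\label{trap}
\ii\partial_tu+(\Delta-a^2|x|^2)u=|u|^{p-1}u,\qquad a>0,
\end{equation}
for random radial data on $\R^2$ and odd integers $p\geq3$. He obtained almost sure global solutions and an invariant Gibbs measure. Through the lens transform he also obtained almost sure scattering for
\begin{equation}\label{free}
\ii\partial_tu+\Delta u=|u|^{p-1}u.
\end{equation}
He conjectured that the restriction to odd powers can be removed, and raised the problem of constructing a Gibbs measure for (\ref{free}) itself.

In this paper we treat both questions for radial solutions, in every dimension $d\geq2$ and for every real $p$ with
\begin{equation}\label{range}
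1<p<p_*,\qquad p_*=\infty\ \ (d=2),\qquad p_*=\frac{d+2}{d-2}\ \ (d\geq3).
\end{equation}
This includes the cubic equation on $\R^3$. It is exactly the range in which the potential energy of the Gaussian data is finite.

\subsection{Gibbs measures and radial random data}

The use of Gibbs measures for NLS goes back to Lebowitz-Rose-Speer \cite{LRS88} and Bourgain \cite{Bo94}. For radial data on a ball, invariance was proved by Tzvetkov \cite{Tz08}, Bourgain-Bulut \cite{BB14} and Forlano-Wang \cite{FW25}, in dimension two and for the cubic equation in dimension three; see also \cite{BCST26}. The threshold $p_*$ for the measure on the ball is studied by Oh-Tolomeo-Tzvetkov-Wang \cite{OTTW26}. Radial Gibbs measures with harmonic potential in higher dimensions, as static objects, are studied in \cite{RSTW22}.

For (\ref{free}) in one dimension, Burq-Thomann \cite{BT20} proved almost sure scattering for all $p>3$. The closest result to ours in higher dimensions is due to Latocca \cite{La20}. For the radial data used here, he proved global existence when $p\leq1+\frac4d$, and scattering when in addition $p>1+\frac2d$ and $d\leq10$. To our knowledge, no almost sure global result for these data was available for $p>1+\frac4d$, apart from the odd powers in dimension two.

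Invariant Gibbs measures for (\ref{free}) without confinement were constructed on the line by Bourgain \cite{Bo00} for the cubic equation, and by Bringmann-Staffilani \cite{BS25} for $3\leq p\leq5$. Cacciafesta-de Suzzoni \cite{CS15} considered a localized nonlinearity on the line, and Xu \cite{Xu14} the radial cubic wave equation on $\R^3$. The latter has finite speed of propagation, which (\ref{free}) lacks.

The restrictions in \cite{De12} and \cite{La20} come from solving for the nonlinear part of the solution in a Sobolev space. We avoid this step. The equation is \emph{deterministically} locally well-posed for data whose linear evolution is continuous in $L^{p+1}$. This space is preserved by the nonlinear flow, and it carries the Gaussian measure in the whole range (\ref{range}). The underlying use of the dispersive estimate is classical (Ginibre-Velo \cite{GV79}, Cazenave-Weissler \cite{CW98}). It was applied to random data by Pocovnicu-Wang \cite{PW18}, and to bound $L^{p+1}$ norms in \cite{La20}. To globalize we use an inequality between measures due to Burq-Thomann \cite{BT20}. For scattering we use, in the spirit of Tsutsumi-Yajima \cite{TY84}, only the time integral of the potential energy.

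The Gibbs measure of (\ref{free}) is obtained by letting $a\to0$. In the massless two-dimensional case there is no limiting Gaussian measure to compare with, and the nonlinearity has to control the field at infinity. We prove that the field decays by an integration by parts. We prove that the measures converge by Ginibre's inequality, as is done for cutoffs in constructive field theory \cite{Si74}. The limiting solutions are then identified by a deterministic uniqueness theorem, whose proof localizes in space and frequency at once, as in \cite{Bo00}.

Radial symmetry is essential for our probabilistic estimates, and we prove no existence result for $p\geq p_*$. We also do not recover the gain of almost one derivative shown in \cite{De12} for odd powers in dimension two.

\subsection{Notation and preliminaries}\label{notation}

We assume $d\geq2$ and (\ref{range}). Functions are radial unless stated otherwise, and we write $u(r)$ for the value on $|x|=r$. Let $B_R=\{|x|<R\}$ and $\langle f,g\rangle=\int f\bar g$, and set
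\[
q=p+1,\quad q'=\frac qp,\quad \sigma=d\Big(\frac12-\frac1q\Big),\quad F(u)=|u|^{p-1}u,\quad W(u)=\frac2q\|u\|_{L^q}^q.
\]
Condition (\ref{range}) says precisely that $0<\sigma<1$. Solutions are understood in the sense of distributions.

For $a>0$ and a chemical potential $m\geq0$, let
\[
\bH=-\Delta+a^2|x|^2+m,\qquad S(t)=e^{-\ii t\bH},\qquad \|u\|_{\cH^s}=\|\bH^{s/2}u\|_{L^2}.
\]
On radial functions $\bH$ has a real orthonormal eigenbasis $(e_k)_{k\geq0}$, with eigenvalues $\Lambda_k=a(4k+d)+m$. The operator $S(\pi/a)$ is a scalar of modulus one. Hence
\[
X=\{u\in\mathcal S'_{\rm rad}:S(\cdot)u\in C(\R,L^q)\},\qquad \|u\|_X=\sup_t\|S(t)u\|_{L^q},
\]
is a separable Banach space, on which $S(t)$ is a strongly continuous group of isometries.

Let $g_k$ be independent complex Gaussians with density $\pi^{-1}e^{-|z|^2}$. We denote by $\mu=\mu_{a,m}$ the law of
\begin{equation}\label{series}
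f=\sum_{k\geq0}\Lambda_k^{-1/2}g_ke_k,
\end{equation}
and define the Gibbs measure by $\dd\nu_{a,m}=Z^{-1}e^{-W}\dd\mu_{a,m}$, where $Z$ normalizes it. By Gaussian integration by parts,
\begin{equation}\label{ibp}
\int\bar\partial_\psi G\,\dd\nu_{a,m}=\int G\,\big(\langle u,\bH\psi\rangle+\langle F(u),\psi\rangle\big)\,\dd\nu_{a,m}.
\end{equation}
Here $\psi\in C_c^\infty$ is real and radial, $G$ is a $C^1$ function with bounded derivatives of finitely many pairings of $u$ with test functions, and $\bar\partial_\psi G(u)=\partial_{\bar\zeta}G(u+\zeta\psi)|_{\zeta=0}$. This identity, which expresses the Gibbs property, also makes sense for $a=0$.

For the equation without potential we need a weighted H\"older space. Fix
\[
\delta=\frac1{4p},\qquad \gamma=\delta(p-1),\qquad 0<\epsilon\leq\frac\gamma8\quad\text{with}\quad q\Big(\frac{d-2}2+2\epsilon\Big)<d.
\]
Let $\cY$ be the space of radial functions, continuous away from the origin, for which
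\[
\|u\|_\cY=\sup_{r\geq1}r^\delta|u(r)|+\sup_{r>0}\ \sup_{0<h\leq\min(r,1)}\frac{r^{\frac{d-1}2}|u(r+h)-u(r)|}{(r+r^{-1})^\epsilon\,h^{\frac12-\epsilon}}
\]
is finite. For all other distributions we put $\|u\|_\cY=\infty$. Finally,
\[
\mathcal C=\big\{u\in C(\R,\mathcal D'(\R^d)):\ \|u(\cdot)\|_\cY\in L^s_\loc(\R)\text{ for all }s<\infty\big\}.
\]

\subsection{Main results and outline}

\begin{theorem}\label{main1}
Let $a>0$ and $m\geq0$. There is a Borel set $\Sigma\subset X$ with $\mu_{a,m}(\Sigma)=1$ such that, for each $u_0\in\Sigma$, equation (\ref{trap}) has a unique solution $u\in C(\R,L^{p+1})$ with $u(0)=u_0$. It satisfies
\[
u-e^{\ii t(\Delta-a^2|x|^2)}u_0\in C(\R,L^2).
\]
The solution maps form a one-parameter group on $\Sigma$ which preserves $\nu_{a,m}$.
\end{theorem}

\begin{theorem}\label{main2}
For $\mu_{1,0}$-almost every $u_0$, equation (\ref{free}) has a unique solution $u\in C(\R,L^{p+1})$ with $u(0)=u_0$. These solutions satisfy
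\begin{equation}\label{decay}
\int\|u(t)\|_{L^{p+1}}^{p+1}\,\dd\nu_{1,0}\lesssim(1+|t|)^{-\frac{d(p-1)}2}.
\end{equation}
If $p>1+\frac2d$, there is $c=c(d,p)>0$ such that almost surely, for some $g_\pm\in\cH^c$,
\begin{equation}\label{scatter}
\|e^{-\ii t\Delta}u(t)-u_0-g_\pm\|_{\cH^c}=O(|t|^{-c})\qquad(t\to\pm\infty).
\end{equation}
If $p\leq1+\frac2d$, then almost surely $e^{-\ii t\Delta}u(t)-u_0$ has no limit in $L^2$ as $t\to\pm\infty$.
\end{theorem}

The data in these theorems have infinite mass almost surely, and uniqueness holds also among non-radial solutions. The next result concerns the measure formally given by $\exp(-\|\nabla u\|_{L^2}^2-m\|u\|_{L^2}^2-W(u))\,\dd u$ on radial functions. The value $m=0$ is allowed.

\begin{theorem}\label{main3}
Let $m\geq0$.

(1) As $a\downarrow0$, the measures $\nu_{a,m}$ converge weakly on $L^{p+1}_\loc(\R^d)$ to a probability measure $\nu_{0,m}$. It is carried by $\cY$ and satisfies (\ref{ibp}) with $a=0$.

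(2) There is a Borel set $\Sigma\subset H^{-3}_\loc(\R^d)$ with $\nu_{0,m}(\Sigma)=1$ such that, for each $u_0\in\Sigma$, equation (\ref{free}) has a unique solution $u\in\mathcal C$ with $u(0)=u_0$. The solution maps form a one-parameter group on $\Sigma$ which preserves $\nu_{0,m}$.

(3) The solution of (\ref{trap}) with data of law $\nu_{a,m}$ converges in law in $C(\R,H^{-3}_\loc)$, as $a\downarrow0$, to the solution of (\ref{free}) with data of law $\nu_{0,m}$.
\end{theorem}

Section \ref{linear} contains the linear estimates, and Section \ref{gauss} the estimates on the Gaussian measure. The local theory is in Section \ref{local}. In Section \ref{global} we globalize it and prove Theorem \ref{main1}. Section \ref{lens} applies the lens transform and proves the positive statements of Theorem \ref{main2}. Theorem \ref{main3} is proved in Sections \ref{limit} and \ref{inv}. Appendix \ref{sharp} shows that the exponents $1+\frac2d$ and $p_*$ are optimal. In Sections \ref{linear}--\ref{lens} constants may depend on $a$ and $m$. In Sections \ref{limit} and \ref{inv} they are independent of $a\in(0,1]$.

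\section{Functional calculus and dispersive estimates}\label{linear}

By Mehler's formula, the kernel of $S(t)$ has modulus $C|\sin2at|^{-d/2}$. Interpolating with unitarity on $L^2$, we get for all $g$, radial or not,
\begin{equation}\label{disp}
\|S(t)g\|_{L^q}\lesssim|\sin2at|^{-\sigma}\|g\|_{L^{q'}}.
\end{equation}

\begin{lemma}\label{proj}
There are finite rank operators $\Pi_n=\pi_n(\bH)$, $n\geq1$, which have norm at most $2$ on $L^q$ and $L^{q'}$ and converge strongly to the identity on both spaces. Moreover
\[
0\leq1-\pi_n(\Lambda)\leq\min(1,\Lambda/n),\qquad 1-\pi_n(\Lambda)\geq\tfrac12\quad\text{for }\Lambda\geq n.
\]
\end{lemma}

\begin{proof}
The kernel of $e^{-\bH/n}$ is dominated by the heat kernel. So these operators are contractions on $L^q$ and $L^{q'}$, and they converge strongly to the identity. The Lebesgue norms of $e_k$ grow at most polynomially, so the eigenfunction expansion of $e^{-\bH/n}$ converges in operator norm on both spaces. Take $\pi_n(\Lambda)=e^{-\Lambda/n}\mathbf 1_{\Lambda\leq M_n}$, with $M_n\geq\max(n,\Lambda_0)$ so large that the omitted part has norm at most $1/n$.
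\end{proof}

We write $V_n$ for the range of $\Pi_n$, and $T_n=1-\Pi_n$.

\begin{lemma}\label{duhamel}
Let $J$ be a compact interval, $t_0\in J$ and $G\in C(J,L^{q'})$. Then
\[
y(t)=-\ii\int_{t_0}^tS(t-s)G(s)\,\dd s
\]
belongs to $C(J,X\cap L^2)$. If $|J|\leq1$, then
\begin{equation}\label{duh}
\sup_J\|y\|_X\lesssim|J|^{1-\sigma}\sup_J\|G\|_{L^{q'}}.
\end{equation}
For every $n$ we have
\begin{equation}\label{mass}
\|T_ny(t)\|_{L^2}^2=2\int_{t_0}^t\operatorname{Im}\langle G(s),T_n^2y(s)\rangle\,\dd s.
\end{equation}
\end{lemma}

\begin{proof}
First suppose that $G$ takes values in some $V_j$. Continuity and (\ref{mass}) are then statements about an ODE. By (\ref{disp}), for every $\tau\in\R$,
\[
\|S(\tau)y(t)\|_{L^q}\lesssim\sup_J\|G\|_{L^{q'}}\int_J|\sin2a(\tau+t-s)|^{-\sigma}\,\dd s.
\]
This gives (\ref{duh}), since $\sigma<1$. Expanding the square, we also have
\[
\|y(t)\|_{L^2}^2\lesssim\sup_J\|G\|_{L^{q'}}^2\iint_{J\times J}|\sin2a(s-s')|^{-\sigma}\,\dd s\,\dd s'.
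\]
For general $G$ we have $\Pi_jG\to G$ in $C(J,L^{q'})$, and these bounds let us pass to the limit.
\end{proof}

\section{The Gibbs measure with harmonic potential}\label{gauss}

We use one fact about Laguerre functions, from Imekraz-Robert-Thomann \cite[Proposition 2.4]{IRT16}: if $2<q<\frac{2d}{d-2}$, there is $\beta\in(0,\frac12)$ such that
\begin{equation}\label{eigen}
\|e_k\|_{L^q}\lesssim\Lambda_k^{-2\beta}.
\end{equation}

\begin{proposition}\label{gaussian}
The measure $\mu$ is carried by $X$, and $\mu(L^2)=0$. For all $A>0$ and $n\geq1$,
\begin{equation}\label{tails}
\mu(\|u\|_X>A)\leq Ce^{-cA^2},\qquad \mu(\|T_nu\|_{L^q}>A)\leq Ce^{-cn^{2\beta}A^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s\geq q$. By Minkowski's inequality, the Gaussian moment bound and (\ref{eigen}), for any coefficients $\tau_k$,
\begin{equation}\label{khin}
\Big(\E\Big\|\sum_k\tau_k\Lambda_k^{-1/2}g_ke_k\Big\|_{L^q}^s\Big)^{1/s}\lesssim\sqrt s\,\Big(\sum_k|\tau_k|^2\Lambda_k^{-1-4\beta}\Big)^{1/2}.
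\end{equation}
Let $f_N$ be the part of (\ref{series}) with $N\leq\Lambda_k<2N$, for dyadic $N$, and let $z(t)=S(t)f_N$. By (\ref{khin}), the $s$-th moments of $\|z(t)\|_{L^q}$ and $\|z'(t)\|_{L^q}$ are $O_s(N^{-2\beta s})$ and $O_s(N^{(1-2\beta)s})$. Since
\[
\|f_N\|_X^s\lesssim\int_0^{\pi/a}\big(\|z\|_{L^q}^s+s\|z\|_{L^q}^{s-1}\|z'\|_{L^q}\big)\,\dd t,
\]
we obtain $\E\|f_N\|_X^s\lesssim_sN^{1-2\beta s}$. Taking $s$ large shows that $\sum_Nf_N$ converges in $X$ almost surely. Fernique's theorem \cite{Fe75} now gives the first bound in (\ref{tails}).

The second bound follows from (\ref{khin}) with $\tau_k=1-\pi_n(\Lambda_k)\leq(\Lambda_k/n)^\beta$. Finally, $\sum\Lambda_k^{-1}|g_k|^2=\infty$ almost surely, so $\mu(L^2)=0$.
\end{proof}

In particular $W<\infty$ almost surely. Thus $\nu_{a,m}$ is well defined and has the same null sets as $\mu_{a,m}$. Both measures are invariant under multiplication by $e^{\ii\theta}$ and under complex conjugation.

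\section{Local theory}\label{local}

To treat Theorems \ref{main1} and \ref{main2} together, we allow a time-dependent coupling. Let $0<T_0\leq\infty$, and let $\lambda\in C^1([0,T_0))$ be positive and monotone, with $\lambda(0)=1$. We consider
\begin{equation}\label{gen}
\ii\partial_tu=\bH u+\lambda(t)F(u),\qquad u(0)=u_0\in X,
\end{equation}
and the truncated problem
\begin{equation}\label{trunc}
\ii\partial_tu_n=\bH u_n+\lambda(t)\Pi_nF(\Pi_nu_n),\qquad u_n(0)=u_0.
\end{equation}
On $V_n$, (\ref{trunc}) is an ODE with a $C^1$ vector field which conserves the $L^2$ norm. On the remaining modes it is linear. It therefore defines homeomorphisms $\Phi_t^n$ of $X$ for all $t<T_0$.

\begin{proposition}\label{lwp}
For every $u_0\in X$, (\ref{gen}) has a maximal solution $u\in C([0,T^*),X)$, where $0<T^*\leq T_0$. It is unique among all solutions that are continuous in $L^q$, and $u-S(t)u_0\in C([0,T^*),L^2)$. Moreover:

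(1) If $T^*<T_0$, then $\int_0^{T^*}\|u(t)\|_X^b\,\dd t=\infty$, where $b=\frac{p-1}{1-\sigma}$.

(2) The set $\{(t,u_0):t<T^*(u_0)\}$ is open, and $\Phi_tu_0:=u(t)$ is continuous on it.

(3) If $t<T^*(u_0)$, then $\Phi_t^nu_0\to\Phi_tu_0$ in $X$.
\end{proposition}

\begin{proof}
A solution that is continuous in $L^q$ satisfies Duhamel's formula, as one sees by testing against linear solutions with Schwartz data. By H\"older's inequality,
\begin{equation}\label{lip}
\|F(u)-F(v)\|_{L^{q'}}\lesssim(\|u\|_{L^q}+\|v\|_{L^q})^{p-1}\|u-v\|_{L^q}.
\end{equation}
Together with (\ref{disp}) this gives uniqueness, first on a short interval and then on the whole common lifespan. No symmetry is used here.

Fix $T<T_0$ and $K\geq1$, and prescribe data of $X$ norm at most $K$ at a time $t_0<T$. Let $J=[t_0,t_0+c_TK^{-b}]\cap[0,T]$, with $c_T$ small. By (\ref{duh}) and (\ref{lip}), the Duhamel map is a contraction, with constant $\frac12$, of the ball of radius $2K$ in $C(J,X)$. The same holds for (\ref{trunc}), uniformly in $n$. This gives existence and (2), and Lemma \ref{duhamel} gives the statement about $L^2$. If $T^*<T$, it also shows that $T^*-t\geq c_T(1+\|u(t)\|_X)^{-b}$, which implies (1).

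Finally, if $u(t_0)$ and $u_n(t_0)$ have norm at most $K$, the contraction estimate gives
\[
\sup_J\|u_n-u\|_X\leq2\|u_n(t_0)-u(t_0)\|_X+C\sup_J\|\Pi_nF(\Pi_nu)-F(u)\|_{L^{q'}}.
\]
The last term tends to zero by Lemma \ref{proj}, because $u(J)$ is compact in $L^q$. We take $K=1+\sup_{[0,t]}\|u\|_X$ and iterate finitely many times to obtain (3).
\end{proof}

\section{Global theory}\label{global}

Define the finite measures and the exponent
\[
\dd\rho_t=e^{-\lambda(t)W}\dd\mu,\qquad \theta(t)=\min(1,\lambda(t)^{-1}).
\]
The inequality in the next proposition is the analogue of those in \cite{BT20}.

\begin{proposition}\label{gwp}
We have $T^*=T_0$ for $\mu$-almost every $u_0$. For each $t<T_0$ and each Borel set $B\subset X$,
\begin{equation}\label{transport}
\rho_0\big(\{u_0:t<T^*(u_0),\ \Phi_tu_0\in B\}\big)\leq\rho_t(B)^{\theta(t)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $W_n=W\circ\Pi_n$ and $\dd\rho_t^n=e^{-\lambda(t)W_n}\dd\mu$. On $V_n$, (\ref{trunc}) is Hamiltonian with the $C^2$ energy $\langle\bH u,u\rangle+\lambda(t)W_n(u)$. It therefore preserves Lebesgue measure, and the derivative of the energy along a solution is $\lambda'W_n$. On the remaining modes, $S(t)$ preserves the corresponding factor of $\mu$. Hence for Borel $A\subset X$ and $h\geq0$,
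\[
\int_{\Phi_t^nA}h\,\dd\rho_t^n=\int_Ah(\Phi_t^nu)\exp\Big(-\int_0^t\lambda'(s)W_n(\Phi_s^nu)\,\dd s\Big)\dd\rho_0^n(u).
\]
Assume $\mu(A)>0$, and let $M(t)=\rho_t^n(\Phi_t^nA)\in(0,1]$. By this formula and Tonelli's theorem, $M$ is locally Lipschitz, with
\[
M'(t)=-\lambda'(t)\int_{\Phi_t^nA}W_ne^{-\lambda(t)W_n}\,\dd\mu\qquad\text{for almost every }t.
\]
If $\lambda'\leq0$, then $M(0)\leq M(t)$. If $\lambda'\geq0$, Jensen's inequality for the concave function $y\log\frac1y$ gives
\[
\int_{\Phi_t^nA}\lambda W_ne^{-\lambda W_n}\,\dd\mu\leq M\log\frac{\mu(\Phi_t^nA)}M\leq M\log\frac1M.
\]
Thus $(\log\frac1M)'\leq\frac{\lambda'}\lambda\log\frac1M$, and so $M(0)\leq M(t)^{1/\lambda(t)}$. In both cases, taking $A=(\Phi_t^n)^{-1}B$, we obtain
\[
\rho_0^n(\Phi_t^nu_0\in B)\leq\rho_t^n(B)^{\theta(t)}.
\]
The densities of $\rho_t^n$ converge boundedly to that of $\rho_t$. By Proposition \ref{lwp}(3) and Fatou's lemma, (\ref{transport}) holds for open $B$. By outer regularity it holds for all Borel $B$.

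Now fix $T<T_0$. On $[0,T]$ the function $\theta$ is bounded below, so (\ref{transport}), (\ref{tails}) and Tonelli's theorem give
\[
\int\int_0^{\min(T,T^*)}\|\Phi_tu_0\|_X^b\,\dd t\,\dd\rho_0(u_0)<\infty.
\]
By Proposition \ref{lwp}(1), $T^*>T$ almost everywhere for $\rho_0$, and hence for $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $\lambda=1$ and $T_0=\infty$. Negative times are handled by the symmetry $u(t)\mapsto\overline{u(-t)}$. Let $\Sigma$ be the set of $u_0\in X$ whose solution of (\ref{gen}) exists for all $t\in\R$. It is a countable intersection of open sets of full measure. By uniqueness, $\Phi_t$ is a group on $\Sigma$.

For $t\geq0$, (\ref{transport}) says that $(\Phi_t)_*\rho_0\leq\rho_0$. These measures have the same total mass, so they are equal, and the group property extends this to $t<0$. Finally, the flow of (\ref{trap}) is $e^{\ii mt}\Phi_t$, and constant phase factors preserve $\Sigma$ and $\rho_0$.
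\end{proof}

\section{Passing to the equation without potential}\label{lens}

In this section $a=1$ and $m=0$. By symmetry we consider positive times only. We write $s$ for the time variable in (\ref{free}), and put $s=\frac12\tan2t$ for $0\leq t<\frac\pi4$. The lens transform (see \cite{Ta09}) is
\[
v(t,x)=(\cos2t)^{-d/2}\,u\Big(s,\frac x{\cos2t}\Big)e^{-\frac\ii2|x|^2\tan2t}.
\]
It maps solutions of (\ref{free}) that are continuous in $L^q$ bijectively to such solutions of (\ref{gen}), with
\[
T_0=\frac\pi4,\qquad\lambda(t)=(\cos2t)^\kappa,\qquad\kappa=\frac{d(p-1)}2-2.
\]
It also satisfies
\begin{equation}\label{conj}
e^{-\ii s\Delta}u(s)=S(-t)v(t),\qquad\|u(s)\|_{L^q}=(1+4s^2)^{-\sigma/2}\|v(t)\|_{L^q}.
\end{equation}
Existence and uniqueness in Theorem \ref{main2} therefore follow from Propositions \ref{lwp} and \ref{gwp}.

Next we claim that
\begin{equation}\label{pot}
\sup_{t<\pi/4}\int\|v(t)\|_{L^q}^q\,\dd\rho_0<\infty.
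\end{equation}
If $\kappa\geq0$, then $\theta=1$, and the claim follows from (\ref{transport}) and (\ref{tails}). If $\kappa<0$, then (\ref{transport}) gives
\[
\rho_0\big(W(v(t))>A\big)\leq\big(e^{-\lambda(t)A}\big)^{1/\lambda(t)}=e^{-A}.
\]
This proves (\ref{pot}). Since $\sigma q=\frac{d(p-1)}2$, (\ref{decay}) follows from (\ref{conj}).

Now assume $p>1+\frac2d$, that is, $\kappa>-1$. Fix $\eta\in(0,\frac12]$ such that $\lambda(1+\lambda)^\eta$ is integrable on $(0,\frac\pi4)$. Let $y(t)=v(t)-S(t)u_0$. We first show that $y$ is bounded in a Sobolev space of positive order.

By (\ref{transport}) and (\ref{tails}),
\[
\rho_0\big(\|T_nv(t)\|_{L^q}>A\big)\leq Ce^{-c\theta(t)n^{2\beta}A^2}.
\]
Under $\rho_0$ the law of $S(t)u_0$ is at most $\mu$, so it obeys the same bound. Combining this with (\ref{pot}) and the uniform boundedness of $T_n$ on $L^q$, we get
\[
\Big(\int\|T_n^2y(t)\|_{L^q}^q\,\dd\rho_0\Big)^{1/q}\lesssim\min\big(1,\theta(t)^{-1/2}n^{-\beta}\big)\lesssim(1+\lambda(t))^\eta n^{-2\beta\eta}.
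\]
We insert this into (\ref{mass}), with $G=\lambda F(v)$. By H\"older's inequality and (\ref{pot}),
\[
\int\sup_{t<\pi/4}\|T_ny(t)\|_{L^2}^2\,\dd\rho_0\lesssim n^{-2\beta\eta}\int_0^{\pi/4}\lambda(1+\lambda)^\eta\,\dd t\lesssim n^{-2\beta\eta}.
\]
By Lemma \ref{proj}, $\|y\|_{\cH^{\beta\eta}}^2\lesssim\sum n^{\beta\eta}\|T_ny\|_{L^2}^2$, where the sum is over $n=1,2,4,\dots$. Hence
\begin{equation}\label{bounded}
\sup_{t<\pi/4}\|y(t)\|_{\cH^{\beta\eta}}<\infty\qquad\text{almost surely}.
\end{equation}

By (\ref{pot}) we also have $\int_0^{\pi/4}\lambda\|v\|_{L^q}^q\,\dd t<\infty$ almost surely. Since $\cH^1\subset L^q$, for $t<t'<\frac\pi4$,
\[
\|S(-t')y(t')-S(-t)y(t)\|_{\cH^{-1}}\lesssim\int_t^{\pi/4}\lambda\|v\|_{L^q}^p\,\dd\tau\leq C(u_0)\Big(\frac\pi4-t\Big)^{\frac{1+\kappa}q}.
\]
Interpolating with (\ref{bounded}), we see that $S(-t)y(t)$ converges in $\cH^{\beta\eta/2}$, at a rate which is a positive power of $\frac\pi4-t$. As $\frac\pi4-t\sim s^{-1}$, (\ref{conj}) gives (\ref{scatter}). The last assertion of Theorem \ref{main2} is proved in Appendix \ref{sharp}.

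\section{The Gibbs measure without potential}\label{limit}

Fix $m\geq0$ and write $\nu_a=\nu_{a,m}$, for $0<a\leq1$. In this section $\|\cdot\|_s$ denotes the norm of $L^s(\nu_a)$.

We first record some properties of $\cY$. Summing increments over dyadic steps near the origin gives
\[
|u(r)|\lesssim\|u\|_\cY\,r^{-\frac{d-2}2-2\epsilon}\qquad(r\leq1),
\]
and the right side belongs to $L^q(B_1)$ by the choice of $\epsilon$. By the Arzel\`a-Ascoli theorem, closed balls of $\cY$ are compact in the Polish space
\[
\mathcal Z=L^q_\loc(\R^d)\cap C(\R^d\setminus\{0\}).
\]
In particular $\|\cdot\|_\cY$ is lower semicontinuous on $\mathcal D'$. We also have
\begin{equation}\label{far}
|u(r)|\lesssim\|u\|_\cY\,r^{-\frac{d-3}2+\epsilon}\qquad(r\geq1).
\end{equation}
This is trivial for $d\leq3$. For $d\geq4$ it follows by summing increments over unit steps from $r$ to infinity.

\subsection{Uniform bounds}

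For a bounded linear functional $L$ on $\cH^1$, put $[L]=\sup_{u\neq0}|L(u)|/\|u\|_{\cH^1}$. Then $L(f)=\sum\Lambda_k^{-1/2}g_kL(e_k)$ is a complex Gaussian of variance $[L]^2$. Evaluation at $r>0$ is such a functional. By the Cauchy-Schwarz inequality, the functional $L(u)=u(r+h)-u(r)$ satisfies
\begin{equation}\label{incr}
[L]^2\lesssim\int_r^{r+h}\varrho^{1-d}\,\dd\varrho\leq hr^{1-d}.
\end{equation}
By Kolmogorov's criterion, $f$ is almost surely continuous away from the origin.

\begin{lemma}\label{dom}
For $s\geq1$ we have $\|L\|_s\lesssim\sqrt s\,[L]$ and $\|L\|_s\lesssim s\|L\|_1$, with absolute constants.
\end{lemma}

\begin{proof}
Consider a probability measure on $\R^j$ whose density is a centered Gaussian density times an even log-concave function. By Brascamp-Lieb \cite[Theorem 5.1]{BL76}, the $s$-th absolute moment of a linear form is at most its Gaussian value. By Borell's lemma \cite{Bor74}, the $L^s$ norm of a linear form is at most $Cs$ times its $L^1$ norm.

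The function $W\circ\Pi_n$ is even and convex. So these facts apply to the first $j\geq\dim V_n$ coefficients of $u$ under the normalized measure $e^{-W\circ\Pi_n}\mu$, and to the real and imaginary parts of the truncated series for $L$. Let $j\to\infty$ and then $n\to\infty$; the densities converge boundedly.
\end{proof}

\begin{proposition}\label{unif}
For every $s<\infty$ we have $\sup_{0<a\leq1}\int\|u\|_\cY^s\,\dd\nu_a<\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{dom} and (\ref{incr}),
\begin{equation}\label{incr2}
\|u(r+h)-u(r)\|_s\lesssim_sh^{\frac12}r^{\frac{1-d}2}.
\end{equation}
The main point is to prove that
\begin{equation}\label{point}
\|u(r)\|_s\lesssim_sr^{-2\delta}\qquad(r\geq1).
\end{equation}
Choose a smooth radial $\psi\geq0$, supported in $r<|x|<r+1$, with $\int\psi=1$ and $\|\psi\|_{H^1}^2\lesssim r^{1-d}$. Let $\xi=\langle u,\psi\rangle$. By (\ref{incr2}),
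\begin{equation}\label{near}
\|u(\varrho)-\xi\|_s\lesssim_sr^{\frac{1-d}2}\qquad(r\leq\varrho\leq r+1).
\end{equation}
If $m+a^2r^2\geq1$, then $[\xi]\leq\|\psi\|_{L^2}$, and (\ref{point}) follows from Lemma \ref{dom} and (\ref{near}).

Otherwise $m+a^2|x|^2\leq4$ on the support of $\psi$. The functional $L(u)=\langle u,\bH\psi\rangle$ then satisfies $[L]=\|\psi\|_{\cH^1}\lesssim r^{(1-d)/2}$. We apply (\ref{ibp}) with $G=\bar\xi$, and use Lemma \ref{dom}, to get
\[
\operatorname{Re}\int\bar\xi\,\langle F(u),\psi\rangle\,\dd\nu_a\leq\|\psi\|_{L^2}^2+\|\xi\|_2\|L\|_2\lesssim r^{1-d}+r^{\frac{1-d}2}\|\xi\|_q.
\]
For complex numbers $\xi$ and $\zeta$, Young's inequality gives
\[
\operatorname{Re}\big(\bar\xi F(\zeta)\big)\geq|\zeta|^q-|\zeta-\xi||\zeta|^p\geq c|\xi|^q-C|\zeta-\xi|^q.
\]
We take $\zeta=u(x)$, integrate against $\psi$, and use (\ref{near}). The result is
\[
\|\xi\|_q^q\lesssim r^{1-d}+r^{\frac{1-d}2}\|\xi\|_q.
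\]
Since $q\leq2p$, this gives $\|\xi\|_q\lesssim r^{(1-d)/(2p)}\leq r^{-2\delta}$. The second inequality of Lemma \ref{dom} and (\ref{near}) now give (\ref{point}).

Consider the intervals $[j,j+2]$ and $[2^{-j},2^{2-j}]$, for $j\geq1$. If $I$ is one of them, let $r_I$ be its left endpoint, and let $[u]_I$ be the H\"older seminorm of order $\frac12-\epsilon$ on $I$. For large $s$, Kolmogorov's criterion and (\ref{incr2}) give $\|[u]_I\|_s\lesssim_sr_I^{(1-d)/2}$. With (\ref{point}) this also gives $\|\sup_{[j,j+2]}|u|\|_s\lesssim_sj^{-2\delta}$. Each pair $r,r+h$ in the definition of $\cY$ lies in one interval $I$ with $r_I\sim r$. Therefore
\[
\int\|u\|_\cY^s\,\dd\nu_a\lesssim_s\sum_{j\geq1}j^{-\delta s}+\sum_I(r_I+r_I^{-1})^{-\epsilon s},
\]
which is finite for large $s$.
\end{proof}

\subsection{Convergence of the measures}

We use Ginibre's inequality \cite{Gi70} in the following form. Consider a probability measure on $\mathbb C^n$, with finite moments, whose density is
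\[
\exp\Big(\sum_{i\neq j}J_{ij}\operatorname{Re}\zeta_i\bar\zeta_j\Big)\prod_iw_i(|\zeta_i|),\qquad J_{ij}\geq0,\quad w_i\geq0.
\]
Then the real parts of any two monomials $\prod_i\zeta_i^{k_i}\bar\zeta_i^{\,l_i}$ have nonnegative covariance.

\begin{lemma}\label{mono}
Let $P(u)$ be a product of finitely many factors of the form $u(r)$ or $\overline{u(r)}$, with $r>0$. Then $\int P\,\dd\nu_a$ is real and nonincreasing in $a$.
\end{lemma}

\begin{proof}
The integral is real by invariance under conjugation. Fix $a<a'$, and a grid $0<r_1<\dots<r_n$ containing the points that occur in $P$. Let $\mathfrak h_a$ be the sesquilinear form of $\bH$ with parameter $a$. Under $\mu_{a,m}$, the vector $\zeta=(u(r_i))_i$ has density proportional to $e^{-Q^a(\zeta)}$, where
\[
Q^a(\zeta)=\min\{\mathfrak h_a(u,u):u(r_i)=\zeta_i\text{ for all }i\}=\sum_{i,j}Q^a_{ij}\zeta_i\bar\zeta_j.
\]
The unique minimizer is $\sum\zeta_i\phi_i^a$. Here $\phi_i^a$ is real, $\phi_i^a(r_j)=\delta_{ij}$, and $\phi_i^a$ is $\mathfrak h_a$-orthogonal to the functions that vanish on the grid.

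Taking the absolute value of a real function does not change $\mathfrak h_a(u,u)$. Applied to $\phi_i^a$, this shows that $\phi_i^a\geq0$. Applied to $\phi_i^a-\phi_j^a$ with $i\neq j$, whose absolute value agrees with $\phi_i^a+\phi_j^a$ on the grid, it shows that $Q^a_{ij}\leq0$. By orthogonality, $Q_{ij}^a=\mathfrak h_a(\phi_i^a,\phi_j^{a'})$ and $Q_{ij}^{a'}=\mathfrak h_{a'}(\phi_i^a,\phi_j^{a'})$. Hence for all $i$ and $j$,
\[
Q^{a'}_{ij}-Q^a_{ij}=(a'^2-a^2)\int|x|^2\phi_i^a\phi_j^{a'}\,\dd x\geq0.
\]

Let $c_i\geq0$ and $0\leq\tau\leq1$, and let $\E_\tau$ be the expectation for the density proportional to
\[
\exp\Big(-(1-\tau)Q^a(\zeta)-\tau Q^{a'}(\zeta)-\sum_ic_i|\zeta_i|^q\Big).
\]
Ginibre's inequality applies to it, and gives
\[
\frac{\dd}{\dd\tau}\E_\tau\operatorname{Re}P=-\sum_{i,j}(Q^{a'}_{ij}-Q^a_{ij})\operatorname{Cov}_\tau(\operatorname{Re}P,\operatorname{Re}\zeta_i\bar\zeta_j)\leq0.
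\]
Thus $\E_1P\leq\E_0P$.

For both $\mu_{a,m}$ and $\mu_{a',m}$, the map $r\mapsto|u(r)|^q$ is continuous into $L^1$, and $W$ is integrable. So we can choose grids and weights for which the Riemann sums $\sum c_i|u(r_i)|^q$ converge to $W$ in $L^1$ of both measures. Passing to the limit proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(1)]
By Proposition \ref{unif}, the family $(\nu_a)$ is tight on $\mathcal Z$, and every limit point is carried by $\cY$. By Lemma \ref{mono} and Proposition \ref{unif}, all joint moments of point values converge as $a\downarrow0$. By Lemma \ref{dom}, $\|u(r)\|_s\leq C_rs$ uniformly in $a$, so the limiting moments determine the finite-dimensional distributions. The limit point is therefore unique. The integrands in (\ref{ibp}) are continuous on $\mathcal Z$ and uniformly integrable, and the term containing $a^2|x|^2$ tends to zero. So (\ref{ibp}) passes to the limit.
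\end{proof}

\section{Uniqueness and invariance}\label{inv}

The difference of two solutions in $\mathcal C$ is not known to lie in $L^2$. We therefore cut it off at radius $R$ and at a frequency $N$ slightly smaller than $R$. The gap between $N$ and $R$ makes the flux through the boundary small. The decay of the field at infinity compensates for the frequencies that are discarded.

\begin{proposition}\label{unique}
Two solutions of (\ref{free}) in $\mathcal C$ which agree at one time agree at all times.
\end{proposition}

\begin{proof}
Let $w=u_1-u_2$. The set of times at which $w=0$ is closed. By translation and time reversal, it suffices to show that $w(0)=0$ implies $w=0$ on some interval $J=[0,\tau]$.

Let $K(t)=1+\|u_1(t)\|_\cY+\|u_2(t)\|_\cY$, which belongs to every $L^s_\loc$. The function $G=F(u_1)-F(u_2)$ satisfies $|G|\leq V|w|$, where $V=p(|u_1|+|u_2|)^{p-1}$, and
\begin{equation}\label{V}
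\|V\|_{L^{q/(p-1)}(B_2)}\lesssim K^{p-1},\qquad V\lesssim K^{p-1}|x|^{-\gamma}\quad(|x|\geq1).
\end{equation}
Let $\chi\in C_c^\infty(B_2)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $B_1$. Let $\varphi\in C_c^\infty(B_1)$ be nonnegative with integral one. For large $R$, put
\[
N=R^{1-\gamma},\quad\chi_R=\chi(\cdot/R),\quad\varphi_N=N^d\varphi(N\cdot),\quad\zeta=\chi_Rw,\quad y=\varphi_N*\zeta.
\]
Then $y$ is continuous in time with values in every Sobolev space, $y(0)=0$, and
\[
(\ii\partial_t+\Delta)y=\varphi_N*(\chi_RG)+E,\qquad E=\varphi_N*\big(2\operatorname{div}(w\nabla\chi_R)-w\Delta\chi_R\big).
\]
For $|x|\geq2$ and $|h|\leq N^{-1}$, the definition of $\cY$ and (\ref{far}) give
\begin{equation}\label{w}
|w(x+h)-w(x)|\lesssim K|x|^{-\frac{d-1}2+\epsilon}N^{-\frac12+\epsilon},\qquad|w(x)|\lesssim K|x|^{-\frac{d-3}2+\epsilon}.
\end{equation}

We first estimate $E$. By (\ref{w}), $\|w\Delta\chi_R\|_{L^2}\lesssim KR^{-\frac12+\epsilon}$. Since $\nabla\varphi_N$ has mean zero and $L^1$ norm $O(N)$,
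\begin{align*}
\|\varphi_N*\operatorname{div}(w\nabla\chi_R)\|_{L^2}&\lesssim N\sup_{|h|\leq1/N}\|(w\nabla\chi_R)(\cdot+h)-w\nabla\chi_R\|_{L^2}\\
&\lesssim K\big(N^{\frac12+\epsilon}R^{-\frac12+\epsilon}+R^{-\frac12+\epsilon}\big).
\end{align*}
As $\epsilon\leq\gamma/8$ and $\gamma<\frac14$, we conclude that
\begin{equation}\label{err1}
\|E\|_{L^2}\lesssim KR^{-\gamma/4}.
\end{equation}

Next we use $|\chi_RG|\leq V|y|+V|\zeta-y|$. The function $\zeta-y$ is supported in $B_{3R}$, and by (\ref{w}) it is $O(K|x|^{-\frac{d-1}2+\epsilon}N^{-\frac12+\epsilon})$ for $|x|\geq2$. By (\ref{V}),
\begin{equation}\label{err2}
\|V(\zeta-y)\|_{L^2(|x|\geq2)}\lesssim K^pN^{-\frac12+\epsilon}R^{\frac12-\gamma+\epsilon}\lesssim K^pR^{-\gamma/4}.
\end{equation}
Near the origin we have
\begin{equation}\label{err3}
\|V(\zeta-y)\|_{L^{q'}(B_2)}\lesssim K^{p-1}\|w-\varphi_N*w\|_{L^q(B_2)}.
\end{equation}
The right side is $O(K^p)$ and tends to zero for almost every $t$. So it tends to zero in every $L^s(J)$.

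Let $\ell=2/\sigma>2$. The pair $(\ell,q)$ is Schr\"odinger admissible. Put
\[
\|y\|_{\mathfrak S}=\|y\|_{L^\infty(J,L^2)}+\|y\|_{L^\ell(J,L^q)}.
\]
We apply the Strichartz estimates for $e^{\ii t\Delta}$ (see \cite[Theorem 2.3.3]{Ca03}). The part of $\chi_RG$ inside $B_2$ is placed in $L^{\ell'}L^{q'}$, and the other terms in $L^1L^2$. Using (\ref{V}) and (\ref{err1})--(\ref{err3}), we obtain
\[
\|y\|_{\mathfrak S}\leq C\big(\|K^{p-1}\|_{L^{1/(1-\sigma)}(J)}+\|K^{p-1}\|_{L^1(J)}\big)\|y\|_{\mathfrak S}+o(1)\qquad(R\to\infty).
\]
Choose $\tau$, independently of $R$, so that the coefficient of $\|y\|_{\mathfrak S}$ is at most $\frac12$. Then $y\to0$ in $L^\infty(J,L^2)$. Since $y(t)\to w(t)$ in $\mathcal D'$, we get $w=0$ on $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(2) and (3)]
Let $u^a$ be the solution of (\ref{trap}) with data of law $\nu_a$. By Theorem \ref{main1}, $u^a(t)$ has law $\nu_a$ for each $t$. Proposition \ref{unif} then gives
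\begin{equation}\label{time}
\sup_{0<a\leq1}\E\int_{-T}^T\|u^a(t)\|_\cY^s\,\dd t<\infty\qquad(T,s<\infty).
\end{equation}
Since $L^{q'}\subset H^{-1}$, the equation shows that $\chi_Ru^a$ is bounded in mean square in $H^1((-T,T),H^{-2})$, for all $T$ and $R$. Hence the laws of $u^a$ are tight on the Polish space $\mathcal P=C(\R,H^{-3}_\loc)$.

Take any sequence $a_j\to0$. By Skorokhod's theorem, after passing to a subsequence and changing the probability space, $u^{a_j}\to u$ in $\mathcal P$ almost surely. By part (1), $u(t)$ has law $\nu_{0,m}$ for every $t$. By lower semicontinuity and Fatou's lemma, $u$ satisfies (\ref{time}), so $u\in\mathcal C$ almost surely.

The embedding $\cY\subset L^q(B_R)$ is compact, so for every $\eta>0$,
\begin{equation}\label{ehrling}
\|g\|_{L^q(B_R)}\leq\eta\|g\|_\cY+C_{\eta,R}\|\chi_Rg\|_{H^{-3}}.
\end{equation}
Together with (\ref{time}), this shows that $u^{a_j}\to u$ in $L^q((-T,T)\times B_R)$ in probability. We can therefore pass to the limit in the equation, and $u$ solves (\ref{free}) almost surely.

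Let $\mathcal N\subset\mathcal P$ be the set of all solutions of (\ref{free}) in $\mathcal C$. It is a Borel set. Indeed, the functionals $\int_{-T}^T\|u\|_\cY^s\,\dd t$ are lower semicontinuous, and by (\ref{ehrling}) the weak form of the equation is continuous on their sublevel sets when $s\geq q$. By Proposition \ref{unique}, the continuous map $u\mapsto u(0)$ is injective on $\mathcal N$. By the Lusin-Souslin theorem, its image $\Sigma$ is Borel, and so is the inverse map $\Psi:\Sigma\to\mathcal N$.

The set $\mathcal N$ is invariant under time translations. So the maps $u_0\mapsto\Psi(u_0)(t)$ form a group on $\Sigma$. The limit process satisfies $u=\Psi(u(0))$ almost surely, and $u(t)$ has law $\nu_{0,m}$ for all $t$. Hence $\nu_{0,m}(\Sigma)=1$, and the group preserves $\nu_{0,m}$. Finally, the law of $u$ is $\Psi_*\nu_{0,m}$, whatever the subsequence. This proves (3).
\end{proof}

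\appendix

\section{Optimality of the exponents}\label{sharp}

We first prove the last assertion of Theorem \ref{main2}, by the argument of Barab \cite{Ba84}. Let $p\leq1+\frac2d$. Then $p\leq2$, and in the notation of Section \ref{lens} we have $\int_0^{\pi/4}\lambda\,\dd t=\infty$.

Suppose that $u_0\in X\setminus L^2$, that the solution is global, and that $g(t)=S(-t)v(t)-u_0$ converges in $L^2$ to some $g_+$ as $t\to\frac\pi4$. Then $v(t)$ converges in $L^2+L^q$ to $v_+=S(\frac\pi4)(u_0+g_+)$, and $v_+\neq0$ because $u_0\notin L^2$. Let $\dd\omega=(1+|x|)^{-d-1}\dd x$. We have $v(t)\to v_+$ in $L^2(\omega)$, and since $p\leq2$, also $F(v(t))\to F(v_+)$ in $L^1(\omega)$. Choose a Schwartz function $\psi$ with $\langle F(v_+),S(\frac\pi4)\psi\rangle=1$. Then
\[
\ii\frac{\dd}{\dd t}\langle g(t),\psi\rangle=\lambda(t)\langle F(v(t)),S(t)\psi\rangle=\lambda(t)(1+o(1)).
\]
So $\langle g(t),\psi\rangle$ diverges, which is a contradiction.

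Now let $d\geq3$ and $p\geq p_*$. We show that $f\notin L^{p+1}(B_1)$ almost surely, so that the weight $e^{-W}$ vanishes. For $r\leq1$, a bump function equal to $1$ on $B_r$ and supported in $B_{2r}$ has squared $\cH^1$ norm $O(r^{d-2})$. By the variance formula of Section \ref{limit}, $\E|f(r)|^2\gtrsim r^{2-d}$. Therefore
\[
\E\|f\|_{L^{p+1}(B_1)}^{p+1}\gtrsim\int_0^1r^{d-1-\frac{(d-2)(p+1)}2}\,\dd r=\infty.
\]
By Fernique's theorem \cite{Fe75}, a measurable seminorm of a Gaussian vector that is finite with positive probability has finite moments. The claim follows.

\end{document}
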